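# The Pass Complexity of Convex Hulls and Linear Programming

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how many passes a streaming algorithm needs to find the $h$ vertices of the convex hull of $n$ points in $\mathbb R^d$ with memory about $hn^\delta$. The answer is $\Theta(d/\delta^2)$ for every $d\ge 6$, and $\Theta(1/\delta)$ in the plane. Thus the improvement from $\delta^{-2}$ to $\delta^{-1}$ passes by Farach-Colton, Li and Tsai is optimal in the plane and impossible from dimension six on.

For fixed $d\ge6$ and memory $h\cdot\operatorname{polylog} n$, the answer is $\Theta((\log n/\log\log n)^2)$. The best previous algorithm used $O(\log^d n)$ passes.

We also prove that linear programming with memory about $n^\delta$ needs $\Omega(d/\delta)$ passes. The streaming version of Clarkson's algorithm is therefore optimal in every dimension. All lower bounds are unconditional and hold for randomized algorithms.

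## 1. Introduction

### Model

The input is a sequence of $n$ points, or $n$ linear constraints, in $\mathbb R^d$. Coordinates are $L$-bit integers, and repetitions are allowed. An algorithm makes passes over the sequence in a fixed order, writes to a write-only output, and must succeed with probability at least $2/3$.

The *hull problem* is to output the vertices (extreme points) of the convex hull. Their number is $h$. In the lower bounds the algorithm has $s$ bits of memory, unlimited computation and free random bits. Logarithms are to base 2.

### Previous results

**Planar hulls.** For constant $\delta$, Chan and Chen [CC] used $O(\delta^{-2})$ passes and $O(\delta^{-2}hn^\delta)$ words. Farach-Colton, Li and Tsai [FLT] reduced this to $O(\delta^{-1})$ passes with $O(\delta^{-1}hn^\delta\log n)$ words. Their unconditional lower bound of $\Omega(h/s)$ passes says nothing once the output fits in memory. Their $\Omega(1/\delta)$ bound applies only to deterministic algorithms that store input points and perform sign tests.

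**Higher dimensions.** Chan and Rahul [CR] gave the first nontrivial algorithm for constant $d>2$. It uses $O(\log^d n)$ passes and $h\log^{O(1)}n$ space.

**Linear programming.** With memory about $n^\delta$, Chan and Chen used $O(\delta^{1-d})$ passes. Assadi, Karpov and Zhang [AKZ] obtained $O(d/\delta)$ passes by adapting Clarkson's algorithm [Cl], and proved an $\Omega(1/\delta)$ lower bound in the plane.

I know of no earlier pass lower bound that grows with $d$ when the memory may be an arbitrary polynomial in $d$. Bounds on total communication, such as those in [BKMS], cannot give one, because $\operatorname{poly}(d,L,\log n)$ communication suffices.

### New results

**Theorem 1 (algorithm).** For every integer $\beta$ with $8\le\beta\le n$, the hull problem can be solved with high probability in polynomial time, using $O(d\log_\beta^2 n)$ passes and $h\beta^3\operatorname{poly}(d,L,\log n)$ bits. The algorithm need not know $h$.

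In the next two theorems, $c_0>0$ is an absolute constant, $d\ge2$, and $\rho=\log n/\log s$.

**Theorem 2 (hull lower bound).** If $d\log n\le s\le n^{c_0}$, then every $s$-bit algorithm for the hull problem needs at least
$$c_0\left(\rho+\left\lfloor\frac{d-2}{4}\right\rfloor\rho^2\right)$$
passes. This holds even on inputs with $h=O(d\rho^2)$ and $L=O(d^2\rho^4\log n)$.

**Theorem 3 (LP lower bound).** If $d\log n\le s\le c_0n/d^4$, then every $s$-bit algorithm deciding feasibility of $n$ linear inequalities in $d$ variables needs at least $c_0d\rho$ passes. This holds even for $L=O(\log n)$.

To compare the bounds, allow memory $n^\delta\operatorname{poly}(d,L,\log n)$, multiplied by $h$ for hulls. Assume that $\delta$ is below a small constant and that $n^\delta\ge d\log n$. On the hard inputs this memory is $n^{O(\delta)}$ bits, so $\rho=\Omega(1/\delta)$. Taking $\beta\approx n^{\delta/3}$ in Theorem 1 gives the following table.

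| Problem | Passes | Upper bound | Lower bound |
|---|---|---|---|
| Hull, $d=2$ | $\Theta(1/\delta)$ | [FLT], constant $\delta$ | Theorem 2 |
| Hull, $d\ge6$ | $\Theta(d/\delta^2)$ | Theorem 1 | Theorem 2 |
| LP, $d\ge2$ | $\Theta(d/\delta)$ | [AKZ] | Theorem 3 |

For fixed $d\ge6$, polylogarithmic $L$ and memory $h\operatorname{polylog}n$, the hull problem thus takes $\Theta((\log n/\log\log n)^2)$ passes. This is the square of the pass complexity of linear programming.

I do not settle the hull problem for $d=3,4,5$. There the answer lies between $\Omega(1/\delta)$ and $O(1/\delta^2)$.

### Idea of the lower bounds

We first encode $\Theta(d\rho)$ steps of pointer chasing in a linear program, almost all of whose constraints are redundant. This gives Theorem 3.

We then place one such program at every node of a tree of depth $\Theta(\rho)$. Its solution selects the only child whose subtree contributes hull vertices, so the programs must be solved one after another.

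The difficulty is that all levels must share the same $O(d)$ coordinates. Level $j$ operates on the $j$th "digit" of a vector $x$. To position its points, it seems to need the earlier digits, which are the solutions that must stay hidden. We supply these digits under a one-time pad, and store the pads in the digits of a second vector $z$. The points of any one level then reveal nothing about earlier solutions, while their union has the required geometry.

## 2. The algorithm

Let $P$ be the input. The first lemma applies Clarkson's reweighting [Cl], in the streaming form of [AKZ], to a lifted linear program.

**Lemma 4.** Given $q\in P$, one can find at most $d+1$ vertices of $\operatorname{conv}P$ whose convex hull contains $q$. This takes $O(d\log_\beta n)$ passes and $\beta\operatorname{poly}(d,L,\log n)$ bits. The failure probability is at most $n^{-C}$, for any chosen constant $C$.

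*Proof.* For $q\in N\subseteq P$, LP duality gives
$$
\begin{aligned}
\operatorname{val}(N)&:=\max\Big\{\sum_{p\in N}\alpha_p\|p\|_2^2:\ \alpha\ge0,\ \sum\alpha_p=1,\ \sum\alpha_pp=q\Big\}\\
&=\min\{\ell(q):\ \ell\text{ affine},\ \ell(p)\ge\|p\|_2^2\text{ for all }p\in N\}.
\end{aligned}
$$
Any feasible $\alpha$ of value $\operatorname{val}(P)$ is supported on vertices of $\operatorname{conv}P$. Indeed, replacing a non-vertex by a convex combination of vertices strictly increases the objective. A basic solution has support at most $d+1$, so it suffices to find $N$ with $\operatorname{val}(N)=\operatorname{val}(P)$.

Say that $p$ *violates* $\ell$ if $\ell(p)<\|p\|_2^2$. Keep a list of affine functions, initially empty. Give $p$ weight $\beta^i$ if it violates exactly $i$ of them. Repeat the following $\tau=\lfloor2(d+1)\log_\beta n\rfloor+1$ times.

1. In one pass, draw $\beta\operatorname{poly}(d,\log n)$ independent samples with probability proportional to weight. Let $N$ consist of these samples and $q$.
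2. Compute a basic optimal $\alpha$ and an optimal $\ell$ for $N$. Append $\ell$ to the list.

Return the support of the best $\alpha$ found. The ellipsoid method solves these programs in polynomial time with $\operatorname{poly}(d,L,\log n)$ extra space.

Violator sets have VC dimension $O(d)$. By the $\varepsilon$-net theorem [HW], with probability $1-n^{-C}$ the violators of each new $\ell$ carry at most a $1/(\beta(d+1))$ fraction of the weight. The final total weight is then at most $ne^{\tau/(d+1)}$.

Suppose no iteration attains $\operatorname{val}(P)$, and fix a basic optimum $\alpha^*$ for $P$. Every $\ell$ in the list is violated by a point in the support of $\alpha^*$, since otherwise
$$\ell(q)=\sum\alpha_p^*\ell(p)\ge\operatorname{val}(P).$$
So some point has final weight at least $\beta^{\tau/(d+1)}$. As $\beta/e\ge\sqrt\beta$, this gives $\tau\le2(d+1)\log_\beta n$, a contradiction. ∎

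The outer loop follows the sample-and-discard pattern used for skylines in [DLNX, CR].

*Proof of Theorem 1.* Maintain a set $V$ of vertices, initially empty. Let $U$ be the multiset of input points outside $\operatorname{conv}V$. Membership in $U$ can be tested as each point arrives. If $U$ is empty, then $V$ is the answer.

Otherwise run a *phase*. In one pass, draw $m=2\beta^2(|V|+1)\lceil\log n\rceil$ independent uniform samples from $U$. Apply Lemma 4 to all of them in parallel, and add the results to $V$. A phase takes $O(d\log_\beta n)$ passes and fits in the claimed memory.

For the analysis, replace any failed call to Lemma 4 by a correct answer. With high probability this changes nothing. Reveal the samples and their results one at a time. While more than $|U|/\beta$ points remain outside the current hull, the next sample is outside it with probability at least $1/\beta$. Each such sample contributes a new vertex.

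By a Chernoff bound, except with probability $e^{-m/(8\beta)}\le n^{-2}$, one of two things happens:

- $|U|$ drops by a factor of at least $\beta$; or
- at least $m/(2\beta)$ new vertices are found, so $|V|+1$ grows by a factor of at least $\beta$.

Hence there are $O(\log_\beta n)$ phases with high probability. ∎

## 3. Two communication problems

Players write messages of fixed lengths on a blackboard, and the output is a function of the blackboard. We work with input distributions, so protocols may be assumed deterministic.

We use the *rectangle property*: the inputs producing a given transcript form a product set. In particular, independent inputs remain independent given the transcript.

Let $\Delta(W\mid Z=z)$ be the total variation distance between the conditional law of $W$ and the uniform law. Let $\Delta(W\mid Z)$ be its expectation over $z$.

**Lemma 5.** Let $W_1,\dots,W_b$ be independent and uniform. Let $Z$ and $y\in[b]$ be jointly distributed with them, where $Z$ has entropy at most $S$. Put $\vartheta(z,i)=\Delta(W_i\mid Z=z)$. Then
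$$\mathbb E\,\vartheta(Z,y)\le\Delta(y\mid Z)+\sqrt{S/b}.$$

*Proof.* Since $0\le\vartheta\le1$, replacing $y$ by an independent uniform index changes the expectation by at most $\Delta(y\mid Z)$. Now apply Pinsker's inequality, concavity of the square root, and $\sum_iI(W_i;Z)\le S$. ∎

### 3.1 Pointer chasing

An instance consists of independent uniform tables $f_1,\dots,f_K:[b]\to[b]$. Alice holds those of odd index and Bob those of even index. Put $a_0=1$ and $a_i=f_i(a_{i-1})$. We call $a_K$ the *endpoint*. For protocols writing at most $S$ bits, set
$$T=\lceil K/2\rceil,\qquad \theta=\sqrt{(S+K\log b)/b}.$$

The next lemma is the standard argument of Nisan and Wigderson [NW], in the form we need.

**Lemma 6.** Suppose Alice and Bob speak alternately, Alice first, and send at most $K-1$ messages in total. Other players, whose inputs are jointly independent of the tables, may speak at any time. Then the transcript $\Pi$ satisfies $\Delta(a_K\mid\Pi)\le(K-1)\theta$.

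*Proof.* By convexity we may condition on the other players' inputs, leaving a two-party protocol. Pad it to messages $M_1,\dots,M_{K-1}$. The sender of $M_i$ owns $f_i$; let that player also announce $a_i$. Write $Z_i=(M_1,a_1,\dots,M_i,a_i)$ and $e_i=\Delta(a_{i+1}\mid Z_i)$, so that $e_0=0$.

Given $Z_{i-1}$, the pair $(M_i,a_i)$ depends only on the sender's input. It is therefore independent of $f_{i+1}$. So the law of $a_{i+1}$ given $Z_i$ is the law of $f_{i+1}(v)$ given $Z_{i-1}$, taken at $v=a_i$. Lemma 5 gives $e_i\le e_{i-1}+\theta$. Finally, $Z_{K-1}$ determines $\Pi$. ∎

In particular, the lemma applies when Alice and Bob have each spoken $T-1$ times.

### 3.2 Nested pointer chasing with pads

Fix a depth $R$ and a finite abelian group $\Gamma$. A *node of level $j$* is a string in $[b]^{j-1}$. Each level $j\in[R]$ has two players, $A_j$ and $B_j$. A player $Q$ of level $j$ holds:

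- its half of a pointer-chasing instance $F_\nu$, for every node $\nu$ of level $j$;
- a *pad* $m^Q_\nu\in\Gamma$, for every node $\nu$ of level at most $j$.

The *special path* starts at $\nu_1=\emptyset$ and continues by $\nu_{j+1}=\nu_jy_j$, where $y_j$ is the endpoint of $F_{\nu_j}$. The goal is to output $y_R$.

Fix arbitrary *shift functions* $\Lambda_j=\Lambda_j(F_{\nu_1},\dots,F_{\nu_{j-1}})\in\Gamma$. The *planted distribution* is defined as follows.

1. All tables, and all pads at nodes off the special path, are independent and uniform.
2. Draw independent uniform $\zeta_1,\dots,\zeta_R\in\Gamma$. At node $\nu_j$, the two players of level $j$ receive the pad $\zeta_j+\Lambda_j$. All deeper players receive $\zeta_j$.

**Each single player's input is uniform.** Indeed, given all the tables, that player's pads are independent and uniform.

In a *pass*, the players speak in the order $A_R,B_R,\dots,A_1,B_1$.

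**Lemma 7.** For any shift functions, a protocol with $RT-1$ passes and at most $S$ bits outputs $y_R$ with probability at most $1/b+2R^2K\theta$.

The proof is by pass elimination, as in [GM], but removes $T$ passes at a time. Hiding a correlated subinstance among independent samples from its marginals is an idea used in [ANRW].

*Proof.* We use induction on $R$. Fix $\zeta_1$ by averaging; this fixes the pads at the root. The case $R=1$ is Lemma 6.

Let $R>1$. Write $F=F_\emptyset$ and $y=y_1$, and let $Q$ range over the players of levels at least 2. The input of $Q$ splits into blocks $I_Q=(I_Q^1,\dots,I_Q^b)$, one for each subtree of the root.

Given $F$, the tuple $J=(I_Q^y)_Q$ has a planted distribution $\mu_F$ of depth $R-1$. All other blocks are independent and uniform. Each marginal of $\mu_F$ is uniform.

Let $\Pi$ be the transcript just before $A_1$ speaks in pass $T$. Let $\mathcal U$ be the distribution in which $F$ and all blocks are independent and uniform. Define
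$$\varrho_Q(\pi,i,w)=\frac{\Pr_{\mathcal U}[I_Q^i=w\mid\Pi=\pi]}{\Pr_{\mathcal U}[I_Q^i=w]}.$$
The inputs with transcript $\pi$ form a product set $E_0\times\prod_QE_Q$, where $E_0$ constrains $F$. The planted probability of $(F,J,\pi)$ is therefore
$$
\mathcal U(F)\,\mathbf 1[F\in E_0]\,\mu_F(J)\prod_Q\Pr_{\mathcal U}[I_Q\in E_Q\mid I_Q^y=J_Q]
=\mathcal U(F,\pi)\,\mu_F(J)\prod_Q\varrho_Q(\pi,y,J_Q).
$$

Compare this with the *ideal* law $\mathcal U(F,\pi)\mu_F(J)$. Their total variation distance is
$$
\mathbb E_{\rm ideal}\Big(1-\prod_Q\varrho_Q\Big)_+\le\sum_Q\mathbb E_{\rm ideal}(1-\varrho_Q)_+ .
$$
In the ideal law, $J_Q$ is uniform given $(F,\pi)$. So the $Q$th term equals $\mathbb E_{\mathcal U}\,\vartheta_Q(\Pi,y)$, where $\vartheta_Q(\pi,i)=\Delta_{\mathcal U}(I_Q^i\mid\Pi=\pi)$. Lemmas 5 and 6, applied under $\mathcal U$, bound this by $K\theta$. The distance is thus at most $2RK\theta$.

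Now consider the following experiment. Draw $(F,J,\pi)$ from the ideal law. Each player $Q$ privately extends $J_Q$ to a uniform member of $\{I_Q\in E_Q:I_Q^y=J_Q\}$, or arbitrarily if this set is empty. The players then continue the protocol from $\pi$.

Under the planted distribution, this extension rule is exactly the conditional law of the inputs given $(F,J,\pi)$. So the experiment loses at most $2RK\theta$ in success probability.

Fix $F$, $\pi$ and the private coins by averaging. Everyone can now compute the messages of $A_1$ and $B_1$. What remains is a protocol for $\mu_F$ with $(R-1)T-1$ passes and at most $S$ bits. The induction closes because $2(R-1)^2+2R\le2R^2$. ∎

## 4. Pointer chasing as a linear program

Let $k\ge0$, let $r$ be odd, and put $K=kr+1$ and $D=2k$. Let $b\ge\max(K,32)$ be a power of two. For $y\in[b]$, put $\xi_y=y/(2b)$. All norms from now on are maximum norms.

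Distinct $\xi_y$ differ by at least $1/(2b)$. Hence
$$
|\tau-\xi_y|\le\frac1{8b},\quad y'\ne y
\quad\Longrightarrow\quad
(\tau-\xi_{y'})^2-(\tau-\xi_y)^2\ge\frac1{8b^2}. \tag{1}
$$

A *constraint* is an affine function $g$ of $(u,t)\in\mathbb R^D\times\mathbb R$, read as $g\le0$.

**Lemma 8.** Without communicating, Alice and Bob can turn their tables into $O(Kb^{2r})$ constraints with dyadic coefficients of $O(r\log b)$ bits. Each constraint has a *stage* in $\{0,\dots,2K\}$, known to its owner.

Moreover, there is a set of at most $8K$ *essential* constraints with the following properties. Let $\Omega_j$ be the region defined by the essential constraints of stage at most $j$.

- **(a)** The constraints of stage 0 are all essential and define the cube $[-1,1]^{D+1}$.
- **(b)** Every inessential $g$ of stage $j$ satisfies $g\le g^*-1$ on $\Omega_{j-1}$, where $g^*$ is either $0$ or an essential constraint of stage $j$.
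- **(c)** We have $t=\xi_{a_K}$ throughout $\Omega_{2K}$. This region contains a point $(\sigma,\xi_{a_K})$ with dyadic coordinates of $O(r\log b)$ bits.

The construction uses a recursive planar zoom in the spirit of [KLMY, AKZ]. We additionally need to chain many planar blocks together and to obtain property (b).

*Proof.* For stage 0, Alice writes $\pm u_i-1$ and $\pm t-1$.

**One block.** Split $u$ into $k$ pairs. Block $l\in[k]$ uses the $l$th pair $(X,Y)$ and handles the tables $f_{(l-1)r+1},\dots,f_{lr}$. Put $\lambda=32b^2$. For strings over $[b]$ of length at most $r$, define $X_\emptyset=X$, $Y_\emptyset=Y$ and
$$X_{wy}=\lambda(X_w-\xi_y),\qquad Y_{wy}=\lambda^3(\xi_y^2-2\xi_yX_w-Y_w).$$

Fix a *start* $v\in[b]$, regarded as the last symbol of the empty string. At a string $w$ with $|w|<r$, put $i=(l-1)r+|w|+1$. The owner of $f_i$ is the *mover* at $w$, and the other player is the *waiter*. The *move* at $w$ is $f_i$ applied to the last symbol of $w$.

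A string is *consistent* for a player if it follows the move at every proper prefix where that player is the mover. Put $\chi_w=0$ if $|w|=r-1$, and $\chi_w=1$ otherwise. At each of their consistent strings $w$ with $|w|<r$, the players create these constraints:

- The mover, whose move is $y$, creates $\pm X_{wy}+\lambda^{-3}Y_{wy}-2$ and $Y_{wy}-\chi_w$, at stage $2i-1$.
- The waiter creates $-Y_{wy'}-\chi_w$ for every $y'\in[b]$, at stage $2i$.

Call the mover at $\emptyset$ the *leader* of the block, and the other player the *follower*. The follower's consistent strings and constraints do not depend on $v$.

Add a final block $k+1$. Its leader is the owner of $f_K$, and its only constraints are the leader's $\pm(t-\xi_{f_K(v)})$, at stage $2K-1$.

**Linking the blocks.** Followers write their constraints unchanged. The leader of block 1 uses $v=1$.

Since $r$ is odd, the leader of block $l\ge2$ is the follower of block $l-1$, and is the waiter at its last step. For each of her consistent strings $w$ of length $r$ in block $l-1$, she takes each constraint $g$ that she would create in block $l$ with start equal to the last symbol of $w$. She writes
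$$g-M\,Y_w^{(l-1)},$$
with the stage of $g$. The superscript indicates the block. The constant $M=b^{O(r)}$ is a fixed power of two such that $|g|\le M-1$ on the cube for every possible unlinked $g$.

The bounds on the number and size of the constraints follow directly.

The *true path* in block $l$ is $a_{(l-1)r+1}\cdots a_{lr}$. At each step on it, declare essential the mover's three constraints and the waiter's constraint for the true move. Also declare essential the two final constraints. For linked constraints, take only the copies linked to the true path of the preceding block. Including the cube, this gives $4kr+4k+4\le8K$ constraints.

**Orientation.** Suppose a player creates an unlinked constraint $g$ at $w'$, and $w$ is a prefix of $w'$. We claim that
$$g=C(\mp Y_w+\alpha X_w+\alpha'),\qquad C\ge1,\quad|\alpha|,|\alpha'|\le2\lambda, \tag{2}$$
where the sign is minus exactly when that player is the mover at $w$.

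For $w=w'$, expand the definitions. To pass from $wy$ to $w$, use
$$
\mp Y_{wy}+\alpha X_{wy}+\alpha'
=\lambda^3\Big(\pm Y_w\pm2\xi_yX_w\mp\xi_y^2+\frac{\alpha(X_w-\xi_y)}{\lambda^2}+\frac{\alpha'}{\lambda^3}\Big).
$$
The sign and the roles both flip, and the coefficient bounds persist.

**Proof of (b).** We use induction on the blocks, with this additional claim: on $\Omega_{2lr}$, the true full-length string of block $l$ has $Y_w=0$, and every other full-length string consistent for the follower has $Y_w\ge1$.

By this claim for the preceding block, constraints linked to a false string are at most $-1$. Those linked to the true string equal their unlinked versions. This proves (b) for block $k+1$. For the other blocks, it leaves only the unlinked constraints with the true start.

Consider a true step from $w$ to $wy$, using $f_i$. We have $Y_w\le1$, by the preceding step or by the cube. On $\Omega_{2i-1}$, the mover's first two constraints give
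$$
\lambda|X_w-\xi_y|\le2+\xi_y^2+2\xi_y(X_w-\xi_y)+Y_w\le\tfrac{13}4+|X_w-\xi_y|.
$$
Thus $|X_w-\xi_y|\le4/\lambda$. By (1), every $y'\ne y$ satisfies
$$Y_{wy'}-Y_{wy}\ge4\lambda^2,\qquad |X_{wy'}|\le\lambda. \tag{3}$$
This proves (b) for the waiter's inessential constraints at $w$, with $g^*=-Y_{wy}-\chi_w$.

Now let $g$ be created at a string that first leaves the true path at $wy'$. By consistency, its owner is the waiter at $w$, and hence the mover at $wy'$. Its stage exceeds $2i$. On $\Omega_{2i}$ we have $Y_{wy}\ge-1$, so (2) at $wy'$ and (3) give
$$g\le C(-4\lambda^2+1+2\lambda^2+2\lambda)\le-1.$$
This proves (b) for the block.

The two essential constraints $\pm Y_w$ of the last step force $Y_w=0$ for the true full-length string. For any other full-length string consistent for the follower, $-Y_w$ is an inessential constraint. By (b), $Y_w\ge1$ on $\Omega_{2lr}$. This completes the induction.

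**Proof of (c).** The final essential constraints force $t=\xi_{a_K}$. To define $\sigma$, choose in each block the point where $X_w=Y_w=0$ for the true full-length string. Working backwards with
$$X_w=\xi_y+X_{wy}/\lambda,\qquad Y_w=-\xi_y^2-2\xi_yX_{wy}/\lambda-Y_{wy}/\lambda^3$$
shows that $|X_w|,|Y_w|\le1$ along the true path. So all essential constraints hold. The same formulas give the bit bound. ∎

Next we rescale the constraints so that the essential ones dominate everywhere.

**Lemma 9.** The constraints can be multiplied by powers of two, depending only on their stage and on $b,k,r$, so that the following holds. Let $\varphi$ be the maximum of $0$ and the scaled essential constraints.

- **(i)** The coefficients of each scaled constraint, including its constant term, have absolute values summing to at most 1.
- **(ii)** Every scaled constraint is at most $\varphi$ on all of $\mathbb R^{D+1}$.
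- **(iii)** $\varphi(u,t)\ge\kappa|t-\xi_{a_K}|$ everywhere, and $\varphi(\sigma,\xi_{a_K})=0$.

Here $\kappa\le1$ is a power of two independent of the tables, and $\sigma\in[-1,1]^D\cap\kappa\mathbb Z^D$. Both $\log(1/\kappa)$ and the coefficient lengths are $O((k+1)^2r^2\log b)$.

*Proof.* We use the affine Farkas lemma. If an affine function $f$ is nonpositive on a nonempty polyhedron $\{g_i\le0\}$, then $f\le\sum\alpha_ig_i$ everywhere for some $\alpha_i\ge0$. A basic solution has at most $D+2$ nonzero multipliers, and Cramer's rule bounds them.

By Lemma 8, there is therefore a power of two $H=b^{O((k+1)r)}$, independent of the tables, such that everywhere
$$g-g^*+1\le H\,G_{j-1},\qquad |t-\xi_{a_K}|\le H\,G_{2K}. \tag{4}$$
Here $g$ is any inessential constraint of stage $j$, and $G_i$ is the maximum of $0$ and the unscaled essential constraints of stage at most $i$.

Take $H\ge2$ large enough to bound also the sum of absolute coefficients of every constraint, and the common denominator of $\sigma$. Multiply stage $j$ by $H^{-3j-1}$, and put $\kappa=H^{-6K-2}$. Then (i) and (iii) hold.

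For (ii), let $\hat g$ be the scaled version of an inessential $g$ of stage $j\ge1$. Fix a point $v$. There are three cases.

- If $\|v\|\ge2$, then $\hat g(v)\le H^{-3}\|v\|\le(\|v\|-1)/H\le\varphi(v)$, using a cube constraint.
- If $\|v\|<2$ and $G_{j-1}(v)\ge1/H$, then $\hat g(v)\le2H^{-3j}\le H^{-3j+1}\le\varphi(v)$.
- If $G_{j-1}(v)<1/H$, then (4) gives $g(v)\le g^*(v)$. Since $g^*$ is zero or has the same stage as $g$, we get $\hat g(v)\le\varphi(v)$. ∎

## 5. Proof of Theorem 3

**Parameters.** First assume $\rho\ge\rho_0$, where $\rho_0$ is a sufficiently large absolute constant. Then $s\ge\log n\ge\rho_0$ is also large. Let $r$ be the largest odd integer at most $\rho/50$, and let $b$ be the power of two in $[s^{12},2s^{12})$. For any $k\le d/2$ and $K=kr+1$,
$$r,K\le s,\qquad Kb^{3r}\le n^{0.8},\qquad \theta=O(s^{-4})\ \text{ whenever } S\le4s^4. \tag{5}$$

**Reduction.** Take $k=\lfloor d/2\rfloor$ and the unscaled system of Lemma 8. By (b), its feasible region is $\Omega_{2K}$. Delete the final-block constraints derived from $+(t-\xi_{f_K(v)})$. The remaining false-linked constraints of that block are still redundant, so the feasible region becomes $\Omega_{2K-2}\cap\{t\ge\xi_{a_K}\}$.

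Substitute $t=1/4$. The resulting system has $2k\le d$ variables and is feasible exactly when $a_K\le b/2$. After clearing denominators, its coefficients have $O(r\log b)=O(\log n)$ bits. Repeat a constraint to reach length $n$.

Stream Alice's constraints and then Bob's. By exchanging memory states, they can simulate $T-1$ passes with at most $K-1$ messages. By Lemma 6, the success probability is then at most $1/2+K\theta<2/3$. So at least $T=\Omega(d\rho)$ passes are needed.

**The case $\rho<\rho_0$.** It suffices to prove an $\Omega(d)$ bound. Let $K=\lfloor d/2\rfloor$, and let $b$ be the largest even integer with $4Kb+1\le n$. Use variables $u_i,v_i$ for $i\in[K]$, and constants $u_0=v_0=1$. For every $y\in[b]$, the owner of $f_i$ writes the four inequalities
$$\max\{|u_i-f_i(y)|,\ |v_i-f_i(y)^2|\}\le b^2(v_{i-1}-2yu_{i-1}+y^2).$$
If $(u_{i-1},v_{i-1})=(a_{i-1},a_{i-1}^2)$, the right side is $b^2(a_{i-1}-y)^2$. By induction, the unique solution is $(u_i,v_i)=(a_i,a_i^2)$.

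Add the constraint $u_K\le b/2$. With $S\le Ks$, we have $K\theta=O(\sqrt{d^4s/n})$, which is below $1/6$ for small $c_0$. Lemma 6 again forces at least $T=\Omega(d)$ passes. ∎

## 6. Proof of Theorem 2

Choose $c_0\le1/\rho_0$, so that $\rho\ge\rho_0$. Take $r$ and $b$ as in (5), and put
$$k=\lfloor(d-2)/4\rfloor,\qquad K=kr+1,\qquad D=2k,\qquad R=r.$$

We construct affine functions of $c=(x,z,t)\in\mathbb R^D\times\mathbb R^D\times\mathbb R$. Identify the function $\langle a,c\rangle+a_0$ with the point $(a,a_0)\in\mathbb R^{4k+2}\subseteq\mathbb R^d$. When $k=0$, the vectors $x,z$ and the pads are absent.

### 6.1 The construction

With $\kappa$ from Lemma 9, define the powers of two
$$\gamma=\kappa/b^3,\qquad\omega=\gamma^2,\qquad\eta=\omega^{R+1},\qquad W=\eta^{-R-1},\qquad\varepsilon=\omega/(4W).$$

Use the game of Section 3.2 with $\Gamma=(\omega^R\mathbb Z/\gamma^{-1}\mathbb Z)^D$. Represent pads by vectors in $[0,1/\gamma)^D$. Let $\sigma_j$ and $\varphi_j$ be given by Lemma 9 for the instance $F_{\nu_j}$. The shifts are
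$$\Lambda_j=\sum_{i<j}\omega^{i-1}\sigma_i .$$
For $j\le R+1$, these vectors lie in $\omega^R\mathbb Z^D$ and have norm at most 2.

The point set has three parts.

**Floors.** Put $\psi_y(\tau)=1+\tau^2-(\tau-\xi_y)^2$, which is affine in $\tau$. Set $t_\emptyset=t$ and $\Phi_\emptyset=0$. For a node $\nu$ of level $j\le R$, define
$$t_{\nu y}=(t_\nu-\xi_y)/\omega,\qquad \Phi_{\nu y}=\Phi_\nu+\varepsilon^j\gamma\,\psi_y(t_\nu).$$
Include every $\Phi_\nu$. The floors of level $R+1$ are called *markers*.

**Walls.** Include $\pm c_i-2$ for every coordinate $c_i$ of $c$. Floors and walls do not depend on the input, and we give them to $B_1$.

**Players' functions.** Let $Q$ be a player of level $j$, and let $\nu$ be a node of level $j$. Write $\nu[i]$ for its ancestor of level $i$, with $\nu[j]=\nu$. Define
$$u_\nu^Q=\omega^{1-j}\Big(x+\eta^{-j}\Big(z-\sum_{i\le j}\eta^i\,m^Q_{\nu[i]}\Big)\Big).$$
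For each scaled constraint $g$ that $Q$ derives from its half of $F_\nu$, include
$$\Phi_\nu+\varepsilon^j g(u_\nu^Q,t_\nu). \tag{6}$$
The player can compute these functions from its own input alone.

There are $O(Kb^{3r})\le n$ points, and we repeat one to reach length $n$. Their coordinates are dyadic with
$$O(R^3\log(1/\gamma))=O(d^2\rho^4\log n)$$
bits. A common scaling makes them integers.

### 6.2 The hull has few vertices

Let $\mathcal B=[-3,3]^{2D+1}$. On $\mathcal B$,
$$\|u_\nu^Q\|\le7\omega^{1-R}\eta^{-R}\le W,\qquad |t_\nu|\le4\omega^{-R}\le W.$$
Each function other than a wall is a sum of terms, with at most one term per level. By Lemma 9(i) and $|\psi_y(\tau)|\le1+|\tau|$, the term of level $i$ has absolute value at most $2W\varepsilon^i$. So on $\mathcal B$,
$$\big|\text{sum of the terms of levels greater than }j\big|\le4W\varepsilon^{j+1}=\gamma^2\varepsilon^j. \tag{7}$$
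In particular, each such function has absolute value at most $\gamma^2$ on $\mathcal B$.

The players $A_j$ and $B_j$ hold the same pads along the special path. They therefore use the same map $u^Q_{\nu_j}$, which we call $u_j$.

Call a function *special* if it is a floor on the special path, or has the form (6) with $\nu$ on the special path and $g$ essential. The maximum of the special functions is
$$\Psi=\max\Big\{\Phi_{\nu_{R+1}},\ \max_{j\le R}\big(\Phi_{\nu_j}+\varepsilon^j\varphi_j(u_j,t_{\nu_j})\big)\Big\}.$$

**Lemma 10.** On $\mathcal B$, every floor and every function (6) is at most $\Psi$. The inequality is strict if the function's node is off the special path.

*Proof.* For nodes on the special path, this is Lemma 9(ii).

Otherwise, let $f$ belong to a node that leaves the special path at $\nu_jy$, with $y\ne y_j$. Fix a point of $\mathcal B$, and put $\tau=t_{\nu_j}$ and $e=|\tau-\xi_{y_j}|$. By (7),
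$$f\le\Phi_{\nu_j}+\varepsilon^j\gamma\,(\psi_y(\tau)+\gamma).$$

If $e\le1/(8b)$, then (1) gives $\psi_{y_j}(\tau)-\psi_y(\tau)\ge1/(8b^2)>\gamma$. Hence $f<\Phi_{\nu_{j+1}}\le\Psi$.

If $e>1/(8b)$, then $\psi_y(\tau)\le3/2+e$. Using Lemma 9(iii),
$$\gamma(\psi_y(\tau)+\gamma)\le\gamma(2+e)\le17b\gamma e<\kappa e\le\varphi_j(u_j,\tau).$$
Again $f<\Psi$. ∎

Let $\mathcal S$ consist of the special functions and the walls.

**Lemma 11.** The convex hull of the input is $\operatorname{conv}\mathcal S$, so $h=O(RK)=O(d\rho^2)$. No marker off the special path is a vertex.

*Proof.* Let $f(c)=\langle a,c\rangle+a_0$ be any affine function with $|f|\le1$ and $f\le\Psi$ on $\mathcal B$. We show that $f\in\operatorname{conv}\mathcal S$.

The first condition gives $3\sum_i|a_i|+|a_0|\le1$, where the sum is over the coordinates of $a$. Outside $\mathcal B$, it follows that $f(c)\le\|c\|/3\le\|c\|-2$, which is the value of a wall. Hence $f\le\max\mathcal S$ everywhere.

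Consequently, $(a,a_0)$ lies on or vertically below a point of $\operatorname{conv}\mathcal S$. Otherwise, strictly separate it from $\operatorname{conv}\mathcal S$ plus the downward ray. The separating functional has a nonnegative last coordinate, which a small perturbation makes positive. Normalizing it to $(c,1)$ gives $f(c)>\max\mathcal S(c)$, a contradiction.

Also, $(a,-2)$ is a convex combination of the walls, and $a_0>-2$. So $(a,a_0)$ lies between two points of $\operatorname{conv}\mathcal S$, as required.

By Lemma 10, this argument applies to every input function other than a wall. If $f$ is a marker off the special path, strictness and compactness show that it also applies to $f\pm\alpha$ for some $\alpha>0$. Thus $f$ is the midpoint of two distinct points of the hull. ∎

### 6.3 The special marker is a vertex

Say that the pads *wrap* if, for some $j\le R$, the real vector $\zeta_j+\Lambda_j$ lies outside $[0,1/\gamma)^D$. This has probability at most $2RD\gamma=O(1/s)$.

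**Lemma 12.** If the pads do not wrap, then $\Phi_{\nu_{R+1}}$ is a vertex.

*Proof.* Define $c^*=(x^*,z^*,t^*)$ by
$$x^*=\sum_{i\le R}\omega^{i-1}\sigma_i,\qquad z^*=\sum_{i\le R}\eta^i\zeta_i,\qquad t^*=\sum_{i\le R}\omega^{i-1}\xi_{y_i}.$$
Then $\|c^*\|\le2$, so all walls are nonpositive at $c^*$.

Along the special path, the players of level $j$ hold the pads $\zeta_1,\dots,\zeta_{j-1},\zeta_j+\Lambda_j$. Therefore
$$u_j(c^*)=\omega^{1-j}(x^*-\Lambda_j)+\omega^{1-j}\sum_{i>j}\eta^{i-j}\zeta_i .$$
The first term is within $2\omega$ of $\sigma_j$. The second has norm at most $2\omega^{1-R}\eta/\gamma\le\omega$. Also $|t_{\nu_j}(c^*)-\xi_{y_j}|\le\omega$.

By Lemma 9, $\varphi_j$ is 1-Lipschitz and vanishes at $(\sigma_j,\xi_{y_j})$. So at $c^*$,
$$0\le\varphi_j(u_j,t_{\nu_j})\le3\omega<\gamma/2\le\gamma\psi_{y_j}(t_{\nu_j}).$$
It follows that, at $c^*$ and for every $j\le R$,
$$\Phi_{\nu_j}\le\Phi_{\nu_j}+\varepsilon^j\varphi_j(u_j,t_{\nu_j})<\Phi_{\nu_{j+1}}.$$
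Since $\Phi_{\nu_1}=0$, the special marker is strictly larger at $c^*$ than every other member of $\mathcal S$. It is therefore a vertex of $\operatorname{conv}\mathcal S$. ∎

### 6.4 Completing the reduction

Suppose an $s$-bit algorithm solves the hull problem in at most $RT-1$ passes. Stream the players' points in the order $A_R,B_R,\dots,A_1,B_1$. Each player runs the algorithm on its own points and posts the memory state. If the algorithm outputs a marker $\Phi_\nu$ during that turn, the player also posts the last symbol of one such $\nu$. The protocol outputs the first symbol posted in this way.

Each message has at most $2s$ bits, so $S\le4R^2Ts\le4s^4$. By Lemmas 11 and 12, the protocol outputs $y_R$ whenever the algorithm is correct and the pads do not wrap. This has probability at least $2/3-O(1/s)$.

By Lemma 7 and (5), however, its success probability is at most $1/b+2R^2K\theta=O(1/s)$. This is a contradiction. The number of passes is therefore at least
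$$RT\ge\frac{r(kr+1)}2=\Omega(\rho+k\rho^2).\qquad∎$$

**Remark.** Theorems 2 and 3 also hold in the W-stream model of [FLT], where each pass may rewrite the tape. In the simulation, each player keeps the part of the tape written during its turn.
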